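\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{lmodern,amsmath,amsthm,amssymb,sectsty,geometry,hyperref}
\sectionfont{\centering}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\title{The theorems of Roth and Schmidt for solutions of linear difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
\textbf{{\footnotesize Abstract}} : {\footnotesize Let $f_1,\ldots,f_m$ be Laurent series satisfying linear $q$-difference equations with rational coefficients, where $q$ is not a root of unity. We prove that a non-zero combination $P_1f_1+\cdots+P_mf_m$, with polynomial coefficients of degree at most $n$, vanishes to order at most $mn+O(n^{1-\eta})$, for some $\eta>0$. The factor $m$ is optimal. In the earlier multiplicity estimates, its place is taken by the size of a difference system containing the $f_i$. The result holds in every characteristic, for quotients of solutions, and, over $\C$, for the shift operator. This solves the counterpart, for linear difference equations, of Kolchin's problem on Roth's theorem, whose linear differential case is due to D. V. and G. V. Chudnovsky and to C. F. Osgood. We also prove a subspace theorem for linear forms with such coefficients. Finally, over $\C$, we deduce that a hypertranscendental series has approximation exponent $2$ as soon as it satisfies an algebraic differential equation whose coefficients are solutions of linear difference equations.}

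\section{Introduction}

Let $\K$ be an algebraically closed field. We set $k=\K(z)$ and $F=\K((z))$, and we write $v$ for the order of vanishing at $z=0$. We endow $F$ with one of the following automorphisms.
\begin{enumerate}
\item[(Q)] $\sigma f(z)=f(qz)$, where $q\in\K^*$ is not a root of unity. The characteristic of $\K$ is arbitrary.
\item[(S)] $\sigma f(z)=f(z/(1+z))$, and $\K=\C$. In the variable $x=1/z$, this is the shift $x\mapsto x+1$.
\end{enumerate}
We call $f\in F$ a $\sigma$-holonomic series if there are $a_0,\ldots,a_r\in k$, not all zero, such that
$$a_0f+a_1\sigma f+\cdots+a_r\sigma^rf=0.$$
Equivalently, $f$ is a coordinate of a column vector $g\in F^r$ satisfying a system
\begin{equation}
\label{syst}
\sigma g=Ag,\qquad A\in\mathrm{GL}_r(k),
\end{equation}
for some $r$. By taking direct sums, finitely many $\sigma$-holonomic series can be placed in the same system. These series form a $k$-algebra $\cR$, and we write $\cL\subset F$ for its fraction field. In Case (Q), the field $\cL$ contains the basic hypergeometric series and the Rogers--Ramanujan continued fraction. In Case (S), it contains the ordinary generating series of the Bell numbers and of the Bernoulli numbers.

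Given $f_1,\ldots,f_m\in F$, linear algebra provides polynomials $P_1,\ldots,P_m$ of degree at most $n$, not all zero, with $v(P_1f_1+\cdots+P_mf_m)\geq mn-O(1)$. We ask whether one can do substantially better. The basic case is that of the pair $(1,f)$, with $f\notin k$. We call \emph{exponent} of $f$ the infimum of the numbers $\kappa$ such that $v(Qf-P)\leq\kappa\max(\deg P,\deg Q)+O(1)$ for all polynomials $P$ and $Q\neq0$. It is at least $2$. E. R. Kolchin \cite{Ko} extended Liouville's inequality to solutions of algebraic differential equations, and the question whether they have exponent $2$, as in Roth's theorem, is known as Kolchin's problem. For linear differential equations, it was solved in \cite{CC,Os}.

\begin{thm}[D. V. and G. V. Chudnovsky, C. F. Osgood]
\label{thm_diff}
Let $f_1,\ldots,f_m\in\C((z))$ be solutions of linear differential equations over $\C(z)$, linearly independent over $\C(z)$, and let $\varepsilon>0$. There is a constant $C$ such that
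$$v(P_1f_1+\cdots+P_mf_m)\leq(m+\varepsilon)n+C$$
for all polynomials $P_1,\ldots,P_m$ of degree at most $n$, not all zero.
\end{thm}

This theorem gives no information on irrational $\sigma$-holonomic series. Indeed, recall that a series is hypertranscendental if it is algebraically independent over $k$ together with all its derivatives. The following result is contained in \cite[Theorem 1.2]{ADH}.

\begin{thm}[B. Adamczewski, T. Dreyfus and C. Hardouin]
\label{thm_adh}
If $\K=\C$, every element of $\cR\setminus k$ is hypertranscendental.
\end{thm}

To our knowledge, the best general estimates available for difference equations are the $q$-analogues of Shidlovskii's lemma, due to M. Amou, T. Matala-aho and K. Väänänen \cite{AMV} and to D. Bertrand \cite{Be1,Be2}. They have the shape $v(P_1f_1+\cdots+P_mf_m)\leq rn+O(1)$, where $r$ is the dimension of the $k$-vector space spanned by all the $\sigma^jf_i$. This is sharp when the $f_i$ fill up a whole system. However, $r$ may be arbitrarily large while $m=2$ (see Section \ref{sec_ex}). Our main result replaces $r$ by $m$.

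\begin{thm}
\label{thm_main}
Let $f_1,\ldots,f_m\in\cL$. There are constants $C,\eta>0$ with the following property. If $n\geq1$, if $P_1,\ldots,P_m\in\K[z]$ have degree at most $n$, and if $R=P_1f_1+\cdots+P_mf_m$ is not zero, then
$$v(R)\leq mn+Cn^{1-\eta}.$$
When $f_1,\ldots,f_m$ are the first coordinates of a solution of System \eqref{syst}, one can take $\eta=1/(r^2+1)$.
\end{thm}

In Case (Q), the characteristic may be positive, although K. Mahler \cite{Ma} showed that Roth's theorem then fails for algebraic series. A first consequence concerns rational approximations and Hankel determinants.

\begin{cor}
\label{cor_roth}
Every $f\in\cL\setminus k$ has exponent $2$. Suppose further that $f=\sum_{j\geq0}a_jz^j$, and let $n_1<n_2<\cdots$ be the integers $n\geq1$ such that $\det(a_{i+j})_{0\leq i,j<n}\neq0$. Then $n_{l+1}-n_l=O(n_l^{1-\eta})$ for some $\eta>0$.
\end{cor}

A second one is a quantitative form of Theorem \ref{thm_adh}, with the best possible main term.

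\begin{cor}
\label{cor_measure}
Let $\K=\C$, $f\in\cR\setminus k$, $s\geq0$ and $d\geq1$. There are $C,\eta>0$ such that
$$v\big(P(z,f,f',\ldots,f^{(s)})\big)\leq\binom{s+d+1}{d}n+Cn^{1-\eta}$$
for all $n\geq1$ and all non-zero $P\in\C[z,X_0,\ldots,X_s]$ of degree at most $n$ in $z$ and of total degree at most $d$ in $X_0,\ldots,X_s$.
\end{cor}

We next consider several linear forms at once. Let $w$ run over the places of $k$ over $\K$, that is, over the orders of vanishing at the points of $\mathbb{P}^1(\K)$. For a vector or a matrix $x$, we write $w(x)$ for the minimum of $w$ on its entries. The height of a non-zero $x\in k^m$ is
$$h(x)=-\sum_ww(x).$$
It is unchanged by scaling and by $\sigma$, and it is the largest degree of the entries when these are coprime polynomials. Let $\Sigma$ be the set of places fixed by $\sigma$. It consists of $z=0$ and $z=\infty$ in Case (Q), and of $z=0$ in Case (S). For $w\in\Sigma$, the automorphism $\sigma$ acts on the completion $F_w$ of $k$, and we define $\cR_w\subset\cL_w\subset F_w$ as above. We obtain the following analogue of Schmidt's subspace theorem.

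\begin{thm}
\label{thm_sub}
For each $w\in\Sigma$, let $L_{w,1},\ldots,L_{w,m}$ be linearly independent linear forms in $m$ variables with coefficients in $\cL_w$. Let $\varepsilon>0$. There are a constant $C$ and finitely many proper $k$-subspaces of $k^m$ such that every $x\in k^m$ outside these subspaces satisfies
$$\sum_{w\in\Sigma}\sum_{i=1}^m\big(w(L_{w,i}(x))-w(x)\big)\leq(m+\varepsilon)h(x)+C.$$
\end{thm}

Theorem \ref{thm_sub} also reaches series that are defined by non-linear equations. When $\K=\C$, the field $\cL$ is stable under derivation (see Section \ref{sec_nonlin}), and we may consider algebraic differential equations with coefficients in $\cL$.

\begin{thm}
\label{thm_nonlin}
Let $\K=\C$ and let $f_1,\ldots,f_s\in F$ be differentially algebraic over $\cL$. Suppose that the series $f_i^{(j)}$, for $1\leq i\leq s$ and $j\geq0$, are algebraically independent over $k$. Then, for every $\varepsilon>0$, there is a constant $C$ such that
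$$\min_{1\leq i\leq s}v(Qf_i-P_i)\leq\Big(1+\frac1s+\varepsilon\Big)n+C$$
for all polynomials $Q\neq0,P_1,\ldots,P_s$ of degree at most $n$. In particular, a hypertranscendental series that is differentially algebraic over $\cL$ has exponent $2$.
\end{thm}

\begin{cor}
\label{cor_mixed}
Let $\K=\C$, let $f\in\cR\setminus k$, and let $g\in F\setminus\C$ satisfy an algebraic differential equation over $k$. Then $f+g$ and $fg$ have exponent $2$. So does $g\circ f$ if $v(f)>0$.
\end{cor}

Note that nothing is assumed about the exponent of $g$. Kolchin's problem for $g$ itself is not treated here, and neither are general non-linear difference equations. We do not know whether the error term of Theorem \ref{thm_main} can be replaced by a constant.

Several of our tools come from earlier work. The comparison of the spaces spanned by monomials of degrees $D$ and $D+1$ in the coefficients is the device of N. Steinmetz \cite{St} and of M. Ru and P. Vojta \cite{RV} for moving targets, and it is close to the methods of \cite{CC,Os}. Casorati determinants were used in place of Wronskians in Nevanlinna theory, for periodic moving targets, by R. Korhonen, N. Li and K. Tohge \cite{KLT}, after R. G. Halburd and R. Korhonen \cite{HK}. Lemmas \ref{lem_local} and \ref{lem_global} play the part of the Fuchs relation in \cite{BB,Be1}, and Lemma \ref{lem_stable} is the finiteness principle behind Shidlovskii's lemma \cite{Sh}. We find the exceptional subspaces with the filtrations of G. Faltings and G. Wüstholz \cite{FW}. Auxiliary differential polynomials, which appear in the proof of Theorem \ref{thm_nonlin}, go back to \cite{Ko,CC,Os}.

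Theorem \ref{thm_main} is proved in Section \ref{sec_main} and Theorem \ref{thm_sub} in Section \ref{sec_sub}. From the latter we derive Theorem \ref{thm_nonlin} and Corollary \ref{cor_mixed} in Section \ref{sec_nonlin}. Corollaries \ref{cor_roth} and \ref{cor_measure} are proved in Section \ref{sec_cor}. Section \ref{sec_ex} contains applications to classical series and shows that the assumptions on $\sigma$ are needed.

\section{Proof of Theorem \ref{thm_main}}
\label{sec_main}

We begin with some notation. A difference module over a field $E$ endowed with $\sigma$ is a finite-dimensional $E$-vector space with an additive bijection $\phi$ such that $\phi(ay)=\sigma(a)\phi(y)$ for $a\in E$. On $E^m$, we let $\phi$ act by $\sigma$ on each coordinate, and on tensor products we let it act on each factor. We will often use the following fact: if the vectors $\phi^jy$, $j\geq0$, span a space of dimension $u$, then the first $u$ of them form a basis of this space.

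Valuations and heights of vectors are computed in a fixed basis, and in the product basis for tensor products. We embed exterior powers in tensor powers by
$$y_1\wedge\cdots\wedge y_u\longmapsto\sum_{\pi}\mathrm{sgn}(\pi)\,y_{\pi(1)}\otimes\cdots\otimes y_{\pi(u)}.$$
In every characteristic, this map commutes with $\phi$ and preserves all valuations. For a non-zero vector or matrix $x$ over $k$, we set
$$h_0(x)=h(x)+v(x)=-\sum_{w\neq v}w(x).$$
This quantity is invariant under $\sigma$, and subadditive for matrix, tensor and exterior products. It is at most $n$ when the entries of $x$ are polynomials in $z$ of degree at most $n$.

To a matrix $A\in\mathrm{GL}_r(k)$, we attach the module
\begin{equation}
\label{def_V}
V=\mathrm{M}_r(k),\qquad\phi(e)=\sigma(e)A,\qquad e_j=\phi^j(I_r)\quad(j\geq0).
\end{equation}
Every solution of \eqref{syst} satisfies $\sigma^jg=e_jg$. For $D\geq1$, let $V_D\subset V^{\otimes D}$ be the submodule spanned over $k$ by the vectors $e_j^{\otimes D}$, $j\geq0$, and let $H(D)\geq1$ be its dimension. Then $H$ is the Hilbert function of the Zariski closure of the points $e_j$ in $\mathbb{P}^{r^2-1}_k$. For large $D$, it is therefore a polynomial of degree at most $r^2-1$. Hence, there is a constant $c_0$ such that
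\begin{equation}
\label{hilbert}
H(D+1)\leq\Big(1+\frac{c_0}{D}\Big)H(D),\qquad H(D)\leq c_0D^{r^2-1}\qquad(D\geq1).
\end{equation}

\subsection{A local estimate}

Let $\cP=\bigcup_{e\geq1}\K((z^{1/e}))$. We extend $\sigma$ to $\cP$ by means of a compatible system of roots $q^{1/e}$ in Case (Q), and by $\sigma z^{1/e}=z^{1/e}(1+z)^{-1/e}$ in Case (S). The next lemma is classical.

\begin{lem}
\label{lem_triang}
Every difference module over $\cP$ has a basis $b_1,\ldots,b_d$ such that
$$\phi(b_i)\in a_ib_i+\cP b_1+\cdots+\cP b_{i-1},\qquad a_i\in\cP^*.$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_triang}]
In Case (S), this is part of the formal classification of difference modules; see \cite{Pr} or \cite[Chapter 6]{PS}. In Case (Q), we recall the argument, to make clear that it is valid in every characteristic.

It suffices to show that a simple module has a non-zero morphism to a module of dimension one. A simple module has a basis $b,\phi b,\ldots,\phi^{d-1}b$, with a relation $\sum_{i=0}^dc_i\phi^ib=0$ in which $c_0c_d\neq0$. For $\gamma\in\K^*$ and $s\in\Q$, a morphism to $(\cP,\gamma z^s\sigma)$ is given by a solution $y\in\cP$ of
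$$\sum_{i=0}^dc_i\,q^{si(i-1)/2}z^{si}\gamma^i\sigma^iy=0.$$
Choose $s$ so that the minimum of $v(c_i)+si$ is attained at least twice. After division by a power of $z$, the equation becomes $\sum_i\tilde c_i\gamma^i\sigma^iy=0$, where $\tilde c_i\in\K[[z^{1/e}]]$ for some $e$, and where $\chi(T)=\sum_i\tilde c_i(0)T^i$ has a non-zero root. As $q$ is not a root of unity, we can choose such a root $\gamma$ with $\chi(\gamma q^{j/e})\neq0$ for all $j\geq1$. The coefficients of a solution $y=1+\sum_{j\geq1}y_jz^{j/e}$ are then obtained one after the other.
\end{proof}

We now define a group homomorphism $\nu:\cP^*\to\Q$. Write $a\in\cP^*$ as $a=\gamma z^s(1+b)$, with $\gamma\in\K^*$ and $v(b)>0$.
\begin{enumerate}
\item[(Q)] Since $q$ has infinite order and $\Q$ is divisible, we can fix a homomorphism $\ell:\K^*\to\Q$ with $\ell(q)=1$. We set $\nu(a)=\ell(\gamma)$.
\item[(S)] We fix a $\Q$-linear map $\ell:\C\to\Q$ with $\ell(1)=1$. We set $\nu(a)=-\ell(\beta)$, where $\beta$ is the coefficient of $z$ in $\log(1+b)$.
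\end{enumerate}
In both cases, we have
\begin{equation}
\label{nu}
\nu(\sigma y/y)=v(y)\qquad(y\in\cP^*).
\end{equation}
Indeed, let $s=v(y)$. In Case (Q), the first term of $\sigma y/y$ is $q^s$. In Case (S), we have $\sigma y/y=(1+z)^{-s}(1+b)$ with $v(b)>1$.

\begin{lem}
\label{lem_local}
Let $M$ be a difference module over $F$, with a fixed basis. There is a constant $c_1$ with the following property. If $l,t\geq1$, and if $\omega\in F^l\otimes M^{\otimes t}$ is non-zero and satisfies $\phi\omega=a\omega$ with $a\in F^*$, then
$$v(\omega)\leq\nu(a)+c_1t.$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_local}]
Each of the $l$ components of $\omega$ in $M^{\otimes t}$ satisfies the same equation, so we may suppose that $l=1$. Take a basis $b_1,\ldots,b_d$ of $\cP\otimes M$ as in Lemma \ref{lem_triang}, and write
$$\omega=\sum_Iy_I\,b_{i_1}\otimes\cdots\otimes b_{i_t},\qquad I=(i_1,\ldots,i_t).$$
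Let $I$ be the largest index, in lexicographic order, such that $y_I\neq0$. Comparing the coordinates of index $I$ in $\phi\omega=a\omega$ gives $a_{i_1}\cdots a_{i_t}\sigma(y_I)=ay_I$. By \eqref{nu},
$$v(y_I)=\nu(a)-\nu(a_{i_1})-\cdots-\nu(a_{i_t})\leq\nu(a)+t\max_i|\nu(a_i)|.$$
The vector $(y_I)_I$ is obtained from the coordinates of $\omega$ in the fixed basis through the $t$-th tensor power of a fixed matrix $B$. Thus $v(y_I)\geq v(\omega)+tv(B)$, and the lemma follows.
\end{proof}

\subsection{A global estimate}

\begin{lem}
\label{lem_global}
Let $M$ be a difference module over $k$, with a fixed basis. There is a constant $c_2$ with the following property. If $l,t\geq1$, and if $\delta\in k^l\otimes M^{\otimes t}$ is non-zero and satisfies $\phi\delta=a\delta$ with $a\in k^*$, then
$$\nu(a)\leq h_0(\delta)+c_2t.$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_global}]
Let $x=z$ in Case (Q) and $x=1/z$ in Case (S), so that $\sigma$ is an automorphism of $\K[x]$. When $\delta$ is multiplied by $y\in k^*$, both $\nu(a)$ and $h_0(\delta)$ increase by $v(y)$. We may therefore suppose that the coordinates of $\delta$ are coprime elements of $\K[x]$. The same then holds for $\sigma\delta$.

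Let $B$ be the matrix of $\phi$ on $M$, so that $a\delta=\sigma(\delta)(I_l\otimes B^{\otimes t})$. At every place $w$ other than $x=\infty$, we have $w(\delta)=w(\sigma\delta)=0$, whence
$$tw(B)\leq w(a)\leq-tw(B^{-1}).$$
Consequently,
$$a=\gamma\prod_\xi(x-\xi)^{m_\xi},\qquad\gamma\in\K^*,\quad m_\xi=O(t),$$
where $\xi$ runs over a finite subset of $\K$. This subset and the implied constant depend only on $B$.

In Case (S), we get $\nu(a)=\sum_\xi m_\xi\ell(\xi)=O(t)$. Since $v$ is the place $x=\infty$, we have $h_0(\delta)=0$, and we are done.

In Case (Q), we get
$$\nu(a)=\ell(\gamma)+\sum_{\xi\neq0}m_\xi\ell(-\xi)=\ell(\gamma)+O(t).$$
We apply Lemma \ref{lem_local} over $\K((1/z))$, with $z$, $q$ and $\ell$ replaced by $1/z$, $1/q$ and $-\ell$. The order of $\delta$ at infinity is $-h_0(\delta)$, and the first coefficient of $a$ at infinity is $\gamma$. Hence $-h_0(\delta)\leq-\ell(\gamma)+O(t)$, which completes the proof.
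\end{proof}

\subsection{End of the proof of Theorem \ref{thm_main}}

Multiplying the $f_i$ by a common denominator changes $v(R)$ by a constant. We may thus suppose that they are the first $m$ coordinates of a solution $g$ of \eqref{syst}. We use the module $V$ of \eqref{def_V}, and a subscript $F$ denotes extension of scalars to $F$. With $c=\max(1,h_0(A),-v(A))$, we have
\begin{equation}
\label{size_e}
h_0(e_j)\leq cj,\qquad v(e_j)\geq-cj.
\end{equation}

Let $p=(P_1,\ldots,P_m)$, let $D\geq1$ be an integer to be chosen later, and write $H=H(D)$. In the module $W=k^m\otimes V^{\otimes(D+1)}$, consider the vectors
$$y_j=\phi^j(y_0)=\sigma^j(p)\otimes e_j^{\otimes(D+1)}\qquad(j\geq0).$$
They span a submodule $U$ of $k^m\otimes V_{D+1}$, of dimension
\begin{equation}
\label{dim_u}
u\leq mH(D+1).
\end{equation}
The vector $\delta=y_0\wedge\cdots\wedge y_{u-1}$ spans $\bigwedge^uU$. Hence $\phi\delta=a\delta$ for some $a\in k^*$. Moreover, \eqref{size_e} gives
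\begin{equation}
\label{upper}
h_0(\delta)\leq un+c(D+1)u^2.
\end{equation}

We now bring in the series $R$. Define an $F$-linear map $\Lambda:W_F\to V_F^{\otimes D}$ by
$$\Lambda(x\otimes e\otimes e')=\Big(\sum_{i=1}^mx_i\,(eg)_i\Big)e'\qquad(x\in F^m,\ e\in V_F,\ e'\in V_F^{\otimes D}).$$
It commutes with $\phi$, because $\phi(e)g=\sigma(e)Ag=\sigma(eg)$. It satisfies
\begin{equation}
\label{image}
\Lambda(y_j)=\sigma^j(R)\,e_j^{\otimes D}.
\end{equation}
Since $R\neq0$, the restriction of $\Lambda$ to $U_F$ has rank $H$. In particular, $H\leq u$. Next, consider the linear map
$$\iota:{\textstyle\bigwedge^u}W_F\longrightarrow{\textstyle\bigwedge^H}\big(V_F^{\otimes D}\big)\otimes{\textstyle\bigwedge^{u-H}}W_F,\qquad
x_1\wedge\cdots\wedge x_u\longmapsto\sum_{|I|=H}\pm\Big(\bigwedge_{i\in I}\Lambda x_i\Big)\otimes\Big(\bigwedge_{i\notin I}x_i\Big),$$
where the sign is that of the shuffle defined by $I$. This map also commutes with $\phi$. Therefore $\omega=\iota(\delta)$ satisfies $\phi\omega=a\omega$, with the same $a$.

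We claim that $\omega\neq0$. Indeed, choose a basis $x_1,\ldots,x_u$ of $U_F$ whose last $u-H$ vectors lie in the kernel of $\Lambda$. Then $\delta$ is a non-zero multiple of $x_1\wedge\cdots\wedge x_u$, and the sum above has exactly one non-zero term, that of index $I=\{1,\ldots,H\}$.

On the other hand, let us compute $\omega$ from the basis $y_0,\ldots,y_{u-1}$. By \eqref{image}, every term contains $H$ factors $\sigma^j(R)$, each of order $v(R)$. As $v(p)\geq0$, we deduce from \eqref{size_e} that
\begin{equation}
\label{lower}
v(\omega)\geq Hv(R)-c(D+1)u^2.
\end{equation}

Up to the order of the factors, $\omega$ lies in a module $F^l\otimes V_F^{\otimes t}$ with $1\leq t\leq u(D+1)$, and $\delta$ lies in $k^{m^u}\otimes V^{\otimes u(D+1)}$. Lemmas \ref{lem_local} and \ref{lem_global}, in which we may take $c_1,c_2\geq0$, yield
$$v(\omega)\leq\nu(a)+c_1u(D+1)\leq h_0(\delta)+(c_1+c_2)u(D+1).$$
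Combining this with \eqref{upper} and \eqref{lower}, we obtain
$$Hv(R)\leq un+(2c+c_1+c_2)(D+1)u^2.$$
By \eqref{dim_u} and \eqref{hilbert}, it follows that
$$v(R)\leq mn+O\Big(\frac nD+D^{r^2}\Big),$$
where the implied constant depends neither on $D$, nor on $n$, nor on $p$. We conclude by taking $D=\lceil n^{1/(r^2+1)}\rceil$. \qed

\section{Proof of Theorem \ref{thm_sub}}
\label{sec_sub}

Non-zero elements of $F_w$ with distinct valuations are linearly independent over $\K$. Therefore:
\begin{enumerate}
\item[$(*)$] the valuation $w$ takes finitely many values on a finite-dimensional $\K$-subspace of $F_w$.
\end{enumerate}
We say that $x\in k^m$ is \emph{$C$-free} if it satisfies no relation $\sum_ia_ix_i=0$ with $a\in k^m\setminus\{0\}$ and $h(a)\leq C$. We first treat such vectors, uniformly with respect to the linear forms.

\subsection{The case of free vectors}

\begin{lem}
\label{lem_stable}
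Let $W$ be a difference module over $k$, with a fixed basis. There is a constant $C$ such that every proper submodule of $W$ is annihilated by a non-zero linear form of height at most $C$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_stable}]
A submodule $U$ of dimension $u\geq1$ gives a submodule $\bigwedge^uU$ of dimension one of $\bigwedge^uW$. By the Jordan--Hölder theorem, such submodules fall into finitely many isomorphism classes. Hence there is a finite subset of $k^*$, independent of $U$, such that $\bigwedge^uU$ has a generator $\delta$ with $\phi\delta=a\delta$ for some $a$ in this subset.

The fixed field of $\sigma$ in $k$ is $\K$. Thus, solutions of $\phi\delta=a\delta$ that are linearly independent over $\K$ remain so over $k$, and the solutions form a finite-dimensional $\K$-vector space. Heights are bounded on such a space. So the Plücker vector of $U$ has bounded height. If $U\neq W$, Cramer's rule gives a non-zero linear form vanishing on $U$ whose non-zero coefficients are, up to sign, Plücker coordinates of $U$.
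\end{proof}

\begin{prop}
\label{prop_free}
Let $m\geq1$ and $\varepsilon>0$. For $w\in\Sigma$, let $T_w$ be a finite-dimensional $\K$-subspace of $\cR_w$. There is a constant $C$ with the following property. If, for each $w\in\Sigma$, the linear forms $L_{w,1},\ldots,L_{w,m}$ are linearly independent over $F_w$ and have their coefficients in $T_w$, then every $C$-free vector $x\in k^m$ satisfies
$$\sum_{w\in\Sigma}\sum_{i=1}^m\big(w(L_{w,i}(x))-w(x)\big)\leq(m+\varepsilon)h(x)+C.$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop_free}]
Taking a direct sum of systems, and completing solutions with zeros, we find one matrix $A\in\mathrm{GL}_r(k)$ and solutions $g_w\in F_w^r$ of \eqref{syst} such that $T_w$ lies in the $\K$-span of the coordinates of $g_w$. We use the notation \eqref{def_V}. By \eqref{hilbert}, we can fix $D$ such that
$$u:=mH(D+1)\leq(m+\varepsilon)H(D).$$
We fix bases of $V_D$ and $V_{D+1}$, and we set $W=k^m\otimes V_{D+1}$. All constants below are independent of $x$ and of the forms $L_{w,i}$.

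Let $y_j=\sigma^j(x)\otimes e_j^{\otimes(D+1)}$. Suppose that these vectors do not span $W$. By Lemma \ref{lem_stable}, they are annihilated by a non-zero linear form $\psi$ of bounded height. The vectors $e_j^{\otimes(D+1)}$ with $j<H(D+1)$ span $V_{D+1}$. So, for one of these $j$, the linear form $x'\mapsto\psi(x'\otimes e_j^{\otimes(D+1)})$ is non-zero. It has bounded height and vanishes at $\sigma^jx$. Applying $\sigma^{-j}$, we see that $x$ is not $C$-free, provided that $C$ is large enough.

Hence $y_0,\ldots,y_{u-1}$ is a basis of $W$. Let $\Delta\in k^*$ be its determinant. Each coordinate of $y_j$ is the product of a coordinate of $\sigma^jx$ and of an element of a fixed finite subset of $k$. Thus, at every place,
\begin{equation}
\label{all_places}
w(\Delta)\geq\sum_{j=0}^{u-1}w(\sigma^jx)-c_w,
\end{equation}
with constants $c_w$ that vanish for all but finitely many $w$.

Let us improve this bound for $w\in\Sigma$. Write $L_{w,i}(X)=\sum_{a,b}\gamma_{i,a,b}(g_w)_bX_a$, with $\gamma_{i,a,b}\in\K$. The formula
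$$\Lambda_i(x'\otimes e\otimes e')=\Big(\sum_{a,b}\gamma_{i,a,b}\,(eg_w)_b\,x'_a\Big)e'$$
defines an $F_w$-linear map, which satisfies
\begin{equation}
\label{image_bis}
\Lambda_i\big(x'\otimes e_j^{\otimes(D+1)}\big)=(\sigma^jL_{w,i})(x')\,e_j^{\otimes D}\qquad(x'\in F_w^m,\ j\geq0).
\end{equation}
Here $\sigma^j$ acts on the coefficients of $L_{w,i}$. For each $j$, the $m$ forms $\sigma^jL_{w,i}$ are linearly independent. It follows that $(\Lambda_1,\ldots,\Lambda_m)$ maps $F_w\otimes W$ onto $(F_w\otimes V_D)^m$. Its matrix thus has $mH(D)$ independent rows. We complete it into an invertible matrix $B$ of size $u$ by adding rows of the identity matrix. By \eqref{image_bis} for $j<H(D+1)$, the entries of $B$ lie in a fixed finite-dimensional $\K$-subspace of $F_w$. So does $\det B$, and $(*)$ gives $w(\det B)=O(1)$.

Now consider the matrix with columns $By_0,\ldots,By_{u-1}$. By \eqref{image_bis}, the entries of the $H(D)$ rows attached to $\Lambda_i$ have valuation at least $w(L_{w,i}(x))-O(1)$. The entries of the added rows have valuation at least $w(x)-O(1)$. Taking the determinant, we get
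\begin{equation}
\label{fixed_places}
w(\Delta)\geq uw(x)+H(D)\sum_{i=1}^m\big(w(L_{w,i}(x))-w(x)\big)-O(1).
\end{equation}
Note that $uw(x)=\sum_{j<u}w(\sigma^jx)$, since $\sigma$ fixes $w$. We add \eqref{fixed_places} for $w\in\Sigma$ and \eqref{all_places} for $w\notin\Sigma$. As $\sum_ww(\Delta)=0$ and $h(\sigma^jx)=h(x)$, we find
$$H(D)\sum_{w\in\Sigma}\sum_{i=1}^m\big(w(L_{w,i}(x))-w(x)\big)\leq uh(x)+O(1).$$
Our choice of $D$ gives the result.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm_sub}}

Set $\lambda_{w,i}(x)=w(L_{w,i}(x))-w(x)$. Multiplying $L_{w,i}$ by an element of $\cL_w^*$ changes $\lambda_{w,i}$ by a constant. We may thus suppose that the coefficients have non-negative valuation, so that $\lambda_{w,i}\geq0$. We include the proper subspaces $\{x\in k^m:L_{w,i}(x)=0\}$ among the exceptional ones. Outside them, $(*)$ shows that the $\lambda_{w,i}$ are bounded on vectors of bounded height. It remains to deal with the vectors of large height such that $\sum\lambda_{w,i}(x)\geq(m+\varepsilon)h(x)$.

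Fix an integer $N\geq4m/\varepsilon$. For such a vector, the numbers
$$c_{w,i}=\min\Big(m+1,\ \frac1N\Big\lfloor\frac{N\lambda_{w,i}(x)}{h(x)}\Big\rfloor\Big)$$
have sum greater than $m$, and they take finitely many values. Theorem \ref{thm_sub} is therefore a consequence of the following statement.

\begin{prop}
\label{prop_weights}
Let $c_{w,i}$ be non-negative multiples of $1/N$ whose sum is greater than $m$. There is a proper subspace $W_0$ of $k^m$ that contains every $x$ of sufficiently large height such that
\begin{equation}
\label{weights}
w(L_{w,i}(x))\geq w(x)+c_{w,i}h(x)\qquad(w\in\Sigma,\ 1\leq i\leq m).
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop_weights}]
For $w\in\Sigma$, we filter the space of linear forms over $\cL_w$ by letting the step of index $t$ be the span of the $L_{w,i}$ with $c_{w,i}\geq t$. Subspaces and quotients receive the induced filtrations. The weight $\sum_tt\dim\mathrm{gr}^t$ of a filtered space is the sum of the weights of a subspace and of the corresponding quotient. For a $k$-subspace $W$ of $k^m$, the space of linear forms on $W$ with coefficients in $\cL_w$ is such a quotient. Let $\mu(W)$ be the sum of its weights over $w\in\Sigma$. This is a multiple of $1/N$, and we have $\mu(0)=0$ and $\mu(k^m)>m$.

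Choose $W_0$ of maximal dimension such that $\mu(W_0)\leq\dim W_0$. It is a proper subspace, and
\begin{equation}
\label{excess}
\mu(W)-\mu(W_0)\geq\dim(W/W_0)+\frac1N\qquad\text{whenever }W\supsetneq W_0.
\end{equation}
We fix coordinates on $k^m/W_0$. For each $w\in\Sigma$, we choose a basis $(L'_{w,i})_i$ of the forms vanishing on $W_0$ that is adapted to the filtration, and we let $c'_{w,i}$ be the weight of $L'_{w,i}$. After scaling, these are forms on $k^m/W_0$ with coefficients in $\cR_w$. Every solution of \eqref{weights} satisfies
\begin{equation}
\label{weights_bis}
w(L'_{w,i}(x))\geq w(x)+c'_{w,i}h(x)-O(1).
\end{equation}

Suppose that there is a sequence of solutions $x\notin W_0$ of \eqref{weights} with $h(x)\to\infty$. Let $d\geq1$ be the least integer such that, along a subsequence, the class of $x$ lies in a subspace $W/W_0$ of dimension $d$ having a basis $b_1,\ldots,b_d$ of polynomial vectors of bounded degree. The subspace and its basis may depend on $x$. We keep this subsequence and write the class of $x$ as $y_1b_1+\cdots+y_db_d$. For every $C$, the vector $y\in k^d$ is eventually $C$-free. Otherwise, a relation of bounded height would cut out a smaller subspace with a basis of bounded degree.

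By Cramer's rule, $y$ is the image of $x$ under a matrix whose entries are rational functions of bounded degree. Hence $w(y)\geq w(x)-\gamma_w$ at every place, where $\gamma_w\geq0$ and $\sum_w\gamma_w=O(1)$. Summing over all places, and then over those outside $\Sigma$, we obtain
\begin{equation}
\label{compare}
h(y)\leq h(x)+O(1),\qquad h(y)+\sum_{w\in\Sigma}w(y)\leq h(x)+\sum_{w\in\Sigma}w(x)+O(1).
\end{equation}

For each $w\in\Sigma$, we go through the restrictions of the $L'_{w,i}$ to $W/W_0$ by decreasing weight, and we keep those that are independent of the previous ones. This gives a basis adapted to the quotient filtration, indexed by a set $I_w$ with $d$ elements. Thus
$$\sum_{w\in\Sigma}\sum_{i\in I_w}c'_{w,i}=\mu(W)-\mu(W_0)\geq d+\frac1N,$$
by \eqref{excess}. As forms in $y$, these restrictions have coefficients $L'_{w,i}(b_a)$, which lie in a fixed finite-dimensional $\K$-subspace of $\cR_w$. We apply Proposition \ref{prop_free} in dimension $d$, with $1/(2N)$ in place of $\varepsilon$, and then \eqref{compare}. We get
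\begin{align*}
\sum_{w\in\Sigma}\sum_{i\in I_w}w(L'_{w,i}(x))&\leq d\sum_{w\in\Sigma}w(y)+\Big(d+\frac1{2N}\Big)h(y)+O(1)\\
&\leq d\sum_{w\in\Sigma}w(x)+\Big(d+\frac1{2N}\Big)h(x)+O(1).
\end{align*}
By \eqref{weights_bis}, the left-hand side is at least $d\sum_{w\in\Sigma}w(x)+(d+1/N)h(x)-O(1)$. So $h(x)$ is bounded, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm_nonlin} and Corollary \ref{cor_mixed}}
\label{sec_nonlin}

In this section, $\K=\C$. The automorphism $\sigma$ commutes with the derivation $\partial=z\,d/dz$ in Case (Q), and with $\partial=z^2d/dz$ in Case (S). If $\sigma g=Ag$, then $\sigma(\partial g)=A\,\partial g+(\partial A)g$. Therefore $\cR$ and $\cL$ are stable under $d/dz$. In both cases, we will work with $\theta=z\,d/dz$, which does not decrease $v$ and does not increase the degree of a polynomial.

We keep the assumptions of Theorem \ref{thm_nonlin} and set $\beta=s/(s+1)$. Given an integer $J\geq1$, we introduce variables $X_{i,j}$, for $0\leq i\leq s$ and $0\leq j<J$. Let $\mathcal{H}$ be the $\cL$-vector space of homogeneous polynomials of degree $J$ in these variables, and let $M$ be its dimension. We set
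$$Z_{i,j}=\sum_{l=0}^j\binom jl\theta^{j-l}(f_i)X_{0,l}-X_{i,j}\qquad(1\leq i\leq s,\ 0\leq j<J).$$
Each element of $\mathcal{H}$ can be written in a unique way as a polynomial in the $X_{0,j}$ and the $Z_{i,j}$, with coefficients in $F$.

\begin{lem}
\label{lem_count}
Let $0<\tau<\beta$. Let $\mathcal{Z}\subset\mathcal{H}$ be the subspace of those polynomials in which, after this change of variables, every monomial has degree at least $(\beta-\tau)J$ in the $Z_{i,j}$. If $J$ is large enough, then $\dim_{\cL}\mathcal{Z}\geq(1-\tau)M$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_count}]
The number of monomials of degree $J$ that have degree $b$ in the $Z_{i,j}$ is
$$t_b=\binom{sJ+b-1}{b}\binom{2J-b-1}{J-b},\qquad\text{and}\qquad\frac{t_{b+1}}{t_b}=\frac{sJ+b}{b+1}\cdot\frac{J-b}{2J-b-1}.$$
This ratio is non-increasing in $b$. When $J\to\infty$ and $b/J\to\alpha\in(0,1)$, it tends to
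$$\frac{(s+\alpha)(1-\alpha)}{\alpha(2-\alpha)},$$
which exceeds $1$ exactly when $\alpha<\beta$. Hence there is $\rho>1$ such that $t_{b+1}\geq\rho t_b$ for all large $J$ and all $b\leq(\beta-\tau/2)J$. Since every $t_b$ is at most $M$, the number of forbidden monomials is at most $JM\rho^{-\lfloor\tau J/2\rfloor}$.

After the change of variables, the coefficients of an element of $\mathcal{H}$ lie in the $\cL$-vector space $E_J$ spanned by the products of at most $J$ of the series $\theta^jf_i$, $j<J$. Let us bound its dimension. For each $f_i$, take an algebraic differential equation over $\cL$ of minimal order, and of minimal degree in the highest derivative. Adjoin to $\cL$ the derivatives of $f_i$ up to this order, and the inverse of the value of the separant. We obtain a $\theta$-stable algebra $\cL[y_1,\ldots,y_e]\subset F$, with the $f_i$ among its generators. Let $c$ be such that each $\theta y_a$ is a polynomial of degree at most $c$ in $y_1,\ldots,y_e$. Then $\theta^jf_i$ is a polynomial of degree at most $1+cj$, and so $\dim_{\cL}E_J\leq(1+J+cJ^2)^e$.

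Each forbidden monomial imposes at most $\dim_{\cL}E_J$ linear conditions over $\cL$. The codimension of $\mathcal{Z}$ is thus at most $JM\rho^{-\lfloor\tau J/2\rfloor}(1+J+cJ^2)^e$, which is less than $\tau M$ for large $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_nonlin}]
Let $\kappa=1+1/s+\varepsilon$, so that $\beta\kappa>1$. Suppose that the conclusion fails. By $(*)$, there are then arbitrarily large $n$ and polynomials $P_0=Q\neq0,P_1,\ldots,P_s$ of degree at most $n$ such that
\begin{equation}
\label{good}
v(Qf_i-P_i)\geq\kappa n\qquad(1\leq i\leq s).
\end{equation}
We will show that the fractions $r_i=P_i/Q$ satisfy a differential equation over $k$ that does not depend on $n$.

Fix $0<\tau<\beta$ with
\begin{equation}
\label{choice}
(1-\tau)(\beta-\tau)\kappa>1+\tau,
\end{equation}
and fix $J$ as in Lemma \ref{lem_count}. Complete a basis of $\mathcal{Z}$ into a basis $L_1,\ldots,L_M$ of $\mathcal{H}$. We regard the $L_a$ as linear forms, over $\cL$, in the $M$ monomials of degree $J$ in the $X_{i,j}$.

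Let $T\in\C[z]$ be any non-zero polynomial of degree less than $J$. Let $\xi_T$ be the point with coordinates $X_{i,j}=\theta^j(TP_i)$, and let $x\in\C[z]^M$ be the vector of the values of the monomials at $\xi_T$. Then $x\neq0$, and $h(x)\leq h(x)+v(x)\leq J(n+J)$. By the Leibniz rule, $Z_{i,j}(\xi_T)=\theta^j(T(Qf_i-P_i))$ has order at least $\kappa n$. Hence $v(L_a(x))\geq(\beta-\tau)J\kappa n-O(1)$ when $L_a\in\mathcal{Z}$, while $v(L_a(x))\geq-O(1)$ for the other indices. It follows that
\begin{equation}
\label{big_sum}
\sum_{a=1}^Mv(L_a(x))\geq(1-\tau)(\beta-\tau)\kappa MJn-O(1),
\end{equation}
uniformly in $T$.

We apply Theorem \ref{thm_sub}, with $\tau M$ in place of $\varepsilon$, to the forms $L_a$ at $z=0$. In Case (Q), we take the coordinate forms at infinity, whose contribution is non-negative. If $x$ lies outside the exceptional subspaces, we get
$$\sum_{a=1}^Mv(L_a(x))\leq Mv(x)+(1+\tau)Mh(x)+O(1)\leq(1+\tau)MJn+O(1).$$
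For large $n$, this contradicts \eqref{choice} and \eqref{big_sum}. So $x$ lies in one of finitely many fixed hyperplanes defined over $k$. The product of their equations gives a non-zero homogeneous polynomial $G\in k[X_{i,j}]$ such that, for large $n$, we have $G(\xi_T)=0$ for every $T$ of degree less than $J$.

We now use the freedom in the choice of $T$ to eliminate $Q$. Let $G^*(U,Y)$ be obtained from $G$ by the substitution
$$X_{0,j}=U_j,\qquad X_{i,j}=\sum_{l=0}^j\binom jlY_{i,j-l}U_l\quad(i\geq1).$$
This substitution is invertible where $U_0\neq0$, so $G^*\neq0$. The equality $G(\xi_T)=0$ says that $G^*$ vanishes at $U_j=\theta^j(TQ)$, $Y_{i,j}=\theta^jr_i$. The Wronskian of $Q,zQ,\ldots,z^{J-1}Q$ is non-zero. Hence, as $T$ varies, the vectors $(\theta^j(TQ))_{j<J}$ fill the $\C$-span of a basis of $k^J$, which is Zariski dense in $k^J$. Thus $G^*(U,(\theta^jr_i))$ vanishes identically in $U$. Fix a monomial in $U$ whose coefficient $G_0\in k[Y]$ in $G^*$ is non-zero. Then
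$$G_0\big((\theta^jr_i)_{i,j}\big)=0.$$
Finally, \eqref{good} gives $v(f_i-r_i)\geq(\kappa-1)n$, which tends to infinity. Passing to the limit in $F$, we get $G_0((\theta^jf_i)_{i,j})=0$. This contradicts the algebraic independence of the $f_i^{(j)}$ over $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_mixed}]
The series that are differentially algebraic over a given differential subfield of $F$ form a field. Thus $f+g$ and $fg$ are differentially algebraic over $\cL$. If one of them were so over $k$, then $f$ would be too, contrary to Theorem \ref{thm_adh}. Theorem \ref{thm_nonlin} therefore applies to them.

Now let $y=g\circ f$. The field $E$ generated over $\C$ by $f$ and all the $g^{(j)}\circ f$ has finite transcendence degree. The compositum $\cL E$ is stable under derivation and contains $y$, so $y$ is differentially algebraic over $\cL$. Moreover, $f'=y'/(g'\circ f)$, so that $E(z,y',y'',\ldots)$ is stable under derivation and contains $f$. If $y$ were differentially algebraic over $k$, this field would have finite transcendence degree, again contrary to Theorem \ref{thm_adh}. Hence Theorem \ref{thm_nonlin} applies to $y$.
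\end{proof}

\section{Proof of Corollaries \ref{cor_roth} and \ref{cor_measure}}
\label{sec_cor}

\begin{proof}[Proof of Corollary \ref{cor_roth}]
The first assertion is Theorem \ref{thm_main} for the pair $(1,f)$. For the second, we expand $zf=\sum_ja_jx^{-j-1}$ as a continued fraction in $x=1/z$. It is classical that the $n_l$ are the positive degrees of the denominators of its convergents, and that the convergent with denominator of degree $n_l$ differs from $zf$ by a series of order $n_l+n_{l+1}$ \cite[Chapter 2]{NS}. These facts are formal and hold over every field. This convergent is a quotient $P/Q$ of polynomials in $z$ of degree at most $n_l$. Theorem \ref{thm_main} for $(1,zf)$ gives
$$n_l+n_{l+1}\leq v(Qzf-P)\leq2n_l+Cn_l^{1-\eta}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_measure}]
The $\binom{s+d+1}{d}$ monomials of degree at most $d$ in $f,f',\ldots,f^{(s)}$ belong to $\cR$, which is stable under derivation. By Theorem \ref{thm_adh}, they are linearly independent over $k$. It remains to apply Theorem \ref{thm_main} to them.
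\end{proof}

\section{Examples}
\label{sec_ex}

\subsection{Applications of Theorem \ref{thm_main}}

In Case (Q), consider the Tschakaloff series
$$T(z)=\sum_{j\geq0}q^{j(j-1)/2}z^j,\qquad T(z)=1+zT(qz).$$
Its Hankel determinants are non-zero multiples of the Vandermonde determinants $\det(q^{ij})$, so it is irrational. Let $\alpha_1,\ldots,\alpha_t\in\K^*$ be distinct modulo $q^{\mathbb{Z}}$, and set
$$f(z)=T(\alpha_1z)+\cdots+T(\alpha_tz).$$
On the class of $T(\alpha_iz)$ in $F/k$, the operator $\sigma$ acts as multiplication by $1/(\alpha_iz)$. These classes span pairwise non-isomorphic modules of dimension one, because a constant of the form $\sigma y/y$ is a power of $q$. Hence the class of $f$ generates their direct sum, and every system containing $f$ has size at least $t$. An estimate of Shidlovskii type thus bounds the exponent of $f$ by a number which is at least $t$. By Corollary \ref{cor_roth}, this exponent is $2$, for every $t$ and in every characteristic.

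In Case (S), the generating series $B(z)=1+z+2z^2+5z^3+\cdots$ of the Bell numbers satisfies $\sigma B=1+zB$. It is divergent, hence irrational. Corollary \ref{cor_measure} applies to it, and every irrational element of $\C(z,B,B',B'',\ldots)$ has exponent $2$.

\subsection{Applications of Theorem \ref{thm_nonlin}}

Stirling's expansion reads $\Gamma(x)\sim\sqrt{2\pi}\,x^{x-1/2}e^{-x}f(1/x)$, where
$$f(z)=\exp\Big(\sum_{j\geq1}\frac{B_{2j}}{2j(2j-1)}z^{2j-1}\Big)=1+\frac z{12}+\frac{z^2}{288}-\cdots$$
and the $B_{2j}$ are the Bernoulli numbers. The series
$$y=z+\frac{z^2}2+\frac{d^2}{dx^2}\log f=z+\frac{z^2}2+\sum_{j\geq1}B_{2j}z^{2j+1}$$
is the asymptotic expansion of the trigamma function. It is divergent and satisfies $\sigma y=y-z^2$ in Case (S). Thus $f$ is differentially algebraic over $\cL$. By Theorem \ref{thm_adh}, the series $y$ is hypertranscendental, and hence so is $f$. Therefore Stirling's series has exponent $2$.

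In Case (Q), with $\K=\C$, the series
$$f(z)=\exp\Big(-\sum_{j\geq1}\frac{z^j}{j(1-q^j)^2}\Big)$$
solves the non-linear equation $f(q^2z)f(z)=(1-z)f(qz)^2$. For $|q|<1$, it is the product $\prod_{i\geq0}(1-q^iz)^{i+1}$. The series $y=zf'/f$ satisfies $(\sigma-1)^2y=-z/(1-z)$. If $y$ were rational, the left-hand side would have either no pole or at least two poles in $q^{\mathbb{Z}}$. So $y\in\cR\setminus k$, and we conclude as before that $f$ has exponent $2$.

\subsection{The assumptions on $\sigma$}

Theorem \ref{thm_main} fails if $q$ is a root of unity, say of order $N$. Indeed, the series $\sum_{j\geq1}z^{Nj!}$ is then fixed by $\sigma$ and has infinite exponent. It also fails for the Mahler operator $z\mapsto z^d$, which does not preserve heights. The series
$$f(z)=\sum_{j\geq0}z^{d^j}$$
satisfies $f(z^d)=f(z)-z$, and its partial sums show that its exponent is at least $d$. When $\K$ has characteristic $p$ and $d\geq3$ is a power of $p$, this series is algebraic over $k$; it is Mahler's example \cite{Ma}. In positive characteristic, Corollary \ref{cor_roth} therefore does not extend to the algebraic closure of $\cL$ in $F$.

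\end{document}
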